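\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\ext}{\mathrm{ext}}
\begin{document}

\title{Light photon shells and nonlinear damping\\ outside a black hole}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the spherically symmetric Einstein--Vlasov system for massless particles outside a black hole. We find the sharp threshold for asymptotic stability of the Schwarzschild family. First, we show that every Schwarzschild black hole is a limit of smooth static solutions carrying a thin shell of photons. The mass of the shell tends to zero, and so does its distribution function in $W^{s,p}$ $(s<\frac2p-1)$. Thus massless hair has no mass gap, and asymptotic stability is false in $L^p$ for every $p<2$. Second, we prove that if the $L^2$ norm of the distribution function is less than an absolute constant times the square of the black hole mass, then the exterior converges to a Schwarzschild solution and the local energy decays exponentially. Neither the total mass nor the pointwise size of the data has to be small.
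\end{abstract}

\section{Introduction}

Consider a self-gravitating, spherically symmetric, collisionless gas of massless particles (photons) around a black hole. In ingoing null coordinates the metric is
\[
g=-e^{2\psi}D\,dv^2+2e^{\psi}\,dv\,dr+r^2g_{S^2},\qquad D=1-\frac{2m}{r},
\]
where $m(v,r)$ is the Hawking mass. For a photon with squared angular momentum $L>0$ and covariant radial momentum $P_r>0$, put $w=L/(rP_r)^2$. The photon moves outward if $w<D$ and inward if $w>D$. Its path in the $(r,w)$ plane does not depend on $L$, so the distribution function $f$ enters only through $F(v,r,w)=2\pi^2\int Lf\,dL$ (compare \cite{gundlach}). The Einstein--massless Vlasov system becomes
\begin{subequations}\label{ev}
\begin{gather}
F_v+\frac{e^\psi}{2}(D-w)F_r+\frac{e^\psi w}{r}\Big(\frac{4m}{r}-1-Q-w+wA\Big)F_w=0,\label{vlasov}\\
\psi_r=\frac Ar,\qquad m_r=\frac{Q+DA}{2},\label{radial}\\
m_v=\frac{e^\psi}{4}(B-D^2A),\label{mv}
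\end{gather}
\end{subequations}
with
\[
(A,Q,B)=\frac1{r^2}\int_0^\infty\big(w^{-2},\,w^{-1},\,1\big)F\,dw .
\]
We assume: 1) $F|_{v=0}\ge0$ is smooth, with compact support in $(2M,\infty)\times(0,\infty)$. 2) $m(0,2M)=M>0$, so there is a black hole of initial mass $M$. 3) No radiation comes in from infinity, so $\psi=0$ and $m=M_+$ for large $r$, where the constant $M_+$ is the total mass. Such data have a unique smooth solution on $\{v\ge0,\ r\ge2M\}$; see the Appendix. The photon flow preserves the measure $d\nu=r^{-1}w^{-3/2}\,dr\,dw$, and
\[
\|F(v)\|=\Big(\int_{r\ge2M}F^2\,d\nu\Big)^{1/2}
\]
can only decrease. The system is invariant under $(v,r,m,F)\mapsto(\lambda v,\lambda r,\lambda m,\lambda^2F)$, and so is the ratio $\|F\|/M^2$.

The Schwarzschild solution is $F=0$, $m=M$, $\psi=0$. Its only bound photon orbits lie on the photon sphere $(r,w)=(3M,\frac13)$. They are unstable, so a test gas falls into the hole or escapes. Decay estimates at this linear level were proved in \cite{abj}, \cite{bigorgne}. At the nonlinear level, the stability of Minkowski space is known \cite{dafermos}, \cite{taylor}. Velozo Ruiz \cite{velozo} proved the asymptotic stability of Schwarzschild in spherical symmetry, with exponential decay, for data that are small in a norm controlling $f$ pointwise.

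For a massless scalar field in spherical symmetry much more is true: the exterior of a black hole settles down whatever the size of the data \cite{christodoulou}, \cite{price}. This fails for photons. There are static photon shells with a regular center \cite{aft}, and Andr\'easson \cite{andreasson} constructed static photon shells around a black hole. These shells are highly compact in their own right and are not small perturbations of Schwarzschild. Di Filippo and Rezzolla \cite{dr} studied photons accumulating on exactly circular orbits at $r=3M$, which are singular measures in phase space, and observed that their gravity creates new photon spheres. (Massive particles have stable bound orbits, and behave quite differently \cite{rein}, \cite{eo}.)

To our knowledge, two questions have remained open. Does a regular photon gas need a definite amount of mass in order to stay outside a black hole forever? And which quantity has to be small, for data that may otherwise be large, to guarantee a Schwarzschild final state? We answer both, starting from an idea that Lin and Zeng \cite{lz} introduced for Landau damping. Below, $W^{s,p}$ is the Sobolev--Slobodeckij space.

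\begin{theorem}\label{thm-existence}
Fix $M>0$. For all small $\gamma>0$ there is a smooth static solution $(F_\gamma,m_\gamma,\psi_\gamma)$ of \eqref{ev}, with black hole mass $M$ and total mass $M_\gamma$, such that:

(i) $F_\gamma\ge0$ is not identically zero and is supported in $\{3M<r<3M_\gamma,\ |w-\frac13|\le C\gamma\}$. The mass $M_\gamma$ is continuous in $\gamma$, and $(M_\gamma-M)/\gamma$ has a positive limit as $\gamma\to0$.

(ii) For $1\le p<\infty$ and $s\ge0$,
\[
\|F_\gamma\|_{W^{s,p}}\le C\gamma^{\frac2p-1-s},
\]
while $\|F_\gamma\|$ has a finite positive limit.

(iii) $m_\gamma\to M$ and $\psi_\gamma\to0$ uniformly, and in $W^{s,p}_{\rm loc}$ for $s<1+\frac1p$.
\end{theorem}

So nonlinear damping fails for perturbations of arbitrarily small mass that are also arbitrarily small in $W^{s,p}$ $(s<\frac2p-1)$. Light shells can be stacked, which gives hair of any prescribed mass.

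\begin{corollary}\label{cor-mass}
For any $0<M<M_+$ there is a smooth static solution with black hole mass $M$ and total mass $M_+$, whose matter lies in $3M<r<3M_+$.
\end{corollary}

To state the result in the other direction we need the horizon. We show in Lemma \ref{lem-horizon} that for every solution, the outermost sphere on which $D=0$ has a limiting radius $2M_\infty$, with $M\le M_\infty\le M_+$. There is an outermost outgoing radial light ray $r=r_H(v)$ that stays in $r\le2M_\infty$. We write $\|F(v)\|_\ext$ for the $L^2(\nu)$ norm over $r\ge r_H(v)$, and
\[
E_R(v)=\int_{r_H(v)}^R(A+Q)\,dr
\]
for the local energy. This energy degenerates neither at the horizon nor at the photon sphere.

\begin{theorem}\label{thm-damping}
There is an absolute constant $\varepsilon_0>0$ with the following property. Suppose that a solution of \eqref{ev} satisfies
\begin{equation}\label{small}
\|F(v_0)\|_\ext\le\varepsilon_0M_\infty^2\quad\text{for some }v_0\ge0,
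\end{equation}
as is the case when $\|F(0)\|\le\varepsilon_0M^2$. Then $r_H$ is the event horizon, $\sup_{r\ge r_H(v)}|\psi|\to0$ as $v\to\infty$, and for every $R>2M_\infty$ there are $C,c>0$, depending on $R$ and on the solution, such that
\begin{equation}\label{decay}
E_R(v)+\sup_{r_H(v)\le r\le R}|m(v,r)-M_\infty|\le Ce^{-cv}.
\end{equation}
\end{theorem}

This is a large data result. A gas of nearly radial photons ($w$ very small or very large) can have any mass and an arbitrarily small $L^2$ norm, so the black hole may grow by an arbitrary factor. The supremum of $F$ is not restricted either. Equivalently, every solution obeys an alternative: it converges to Schwarzschild, or it keeps an $L^2$ norm larger than $\varepsilon_0M_\infty^2$ outside the horizon for all time. Together the two theorems give the threshold in the whole Sobolev scale, including the endpoint.

\begin{corollary}\label{cor-threshold}
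Let $1\le p<\infty$ and $s\ge0$. Let $\mathcal C$ be a compact subset of $(2M,\infty)\times(0,\infty)$ with $(3M,\frac13)$ in its interior. All data supported in $\mathcal C$ and sufficiently small in $W^{s,p}$ converge to a Schwarzschild solution if and only if $s\ge\frac2p-1$.
\end{corollary}

\begin{corollary}\label{cor-invariant}
Every static or time-periodic solution with matter outside the horizon, whatever its mass, satisfies $\|F\|_\ext>\varepsilon_0M_\infty^2$.
\end{corollary}

We now explain where the exponent comes from. Lin and Zeng \cite{lz} add to a plasma equilibrium a bump of height and width $\gamma$ at the resonant velocity. The bump is small in $W^{s,p}$ for $s<1+\frac1p$, yet it changes the Penrose integral by an amount of order one. This produces steady waves with trapped particles. Above the critical exponent, a Hardy inequality shows that such a layer is too weak. For a black hole the resonant place is the photon sphere, and the quantity to be changed is the second derivative of the effective potential for photons. A step of height and width $\gamma$ in $m$ changes it by order one, and so can turn the top of the potential barrier into a well. The well holds photons in a $\gamma\times\gamma$ patch of phase space, and these create the required step when $F\sim\gamma^{-1}$. Such a patch has mass of order $\gamma$ and $L^2$ norm of order one.

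For Theorem \ref{thm-damping} we turn this count around. When $\|F\|$ is small, a mass $\mu$ cannot fit in a patch of size $\mu$, and that patch is the only place where its gravity can overcome the instability of the photon sphere. We use this fact in a Morawetz estimate centered at the moving radius $3m(v,r_H(v))$. The multipliers are nonlinear versions of the Morawetz multiplier for Vlasov fields \cite{abj} and of the red-shift multiplier of Dafermos and Rodnianski \cite{redshift}. Before that, large data are reduced to small mass by averaging two exact identities in time. Unlike in the plasma problem, the critical norm is conserved by the flow. This is why we obtain damping for all data below the threshold, and not only the absence of invariant structures.

In Section 2 we construct the static shells. In Section 3 we show that under \eqref{small} all but a small fraction of the mass is absorbed or escapes. Section 4 proves convergence to Schwarzschild, and Section 5 the exponential rate. The Appendix derives \eqref{ev} and treats the Cauchy problem. In Sections 3 and 4, $C$ and $c$ denote absolute positive constants, and $C_F$ denotes a constant that may depend on the solution.

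\section{Existence of light photon shells in $W^{s,p}$ $(s<\frac2p-1)$}

Static solutions are sought, as usual, as functions of the conserved photon energy, cut off at a potential barrier \cite{rein}, \cite{andreasson}. Where $D>0$, put
\[
U=\frac{e^\psi\sqrt D}{r},\qquad w=De^{-2\zeta}.
\]
The function $U$ is the effective potential.

\begin{lemma}\label{lem-static}
Let $F,m,\psi$ be independent of $v$ on an interval of $r$ where $D>0$, with $F$ even in $\zeta$ and $\psi_r=A/r$. Then
\[
Q=\frac2{r^2}\int F\,d\zeta,\qquad \Pi:=\frac{DA-Q}{2}=\frac2{r^2}\int\sinh^2\zeta\,F\,d\zeta,
\]
equation \eqref{mv} holds, and the second equation of \eqref{radial} reads $m_r=Q+\Pi$. If the latter holds, then
\begin{equation}\label{logU}
(\log U)_r=\frac{\Pi+3m/r-1}{r-2m},
\end{equation}
and \eqref{vlasov} is satisfied when $F$ is a function of $U\cosh\zeta$.
\end{lemma}

\begin{proof}
Since $|dw/w|=2\,d\zeta$, the quantities $DA$, $Q$, $B/D$ are the integrals of $2r^{-2}F$ against $e^{2\zeta}$, $1$, $e^{-2\zeta}$. Evenness gives $B=D^2A$ and the formula for $\Pi$. Next, \eqref{logU} follows from $D_r=2m/r^2-(Q+DA)/r$. Finally $U\cosh\zeta=H/\sqrt L$, where $H$ is the Hamiltonian \eqref{ham} of a photon. It is conserved in a static metric.
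\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-existence}]
By scaling we take $M=1$. Fix a smooth nondecreasing function $\varphi$ that vanishes on $(-\infty,0]$ and is positive on $(0,\infty)$. Set
\[
r=3+\gamma x,\qquad m=1+\gamma n(x),\qquad \zeta=\gamma\xi,
\]
and look for a solution of the form
\begin{equation}\label{ansatz}
F=\frac1\gamma\,\varphi\big(h(x)-\gamma^{-2}\log\cosh\gamma\xi\big),\qquad \gamma^2h+\log U=\text{const}.
\end{equation}
Then $Q=r^{-2}q(\gamma,h)$ and $\Pi=\gamma^2r^{-2}k(\gamma,h)$, where
\[
(q,k)=2\int\Big(1,\frac{\sinh^2\gamma\xi}{\gamma^2}\Big)\varphi\big(h-\gamma^{-2}\log\cosh\gamma\xi\big)\,d\xi .
\]
These functions are smooth in $(\gamma,h)$, also at $\gamma=0$, and vanish for $h\le0$. By Lemma \ref{lem-static} we have to solve
\begin{equation}\label{ode}
n'=\frac{q+\gamma^2k}{r^2},\qquad h'=\frac{x-3n-\gamma k/r}{r(r-2m)} .
\end{equation}
We take $n(0)=0$ and $h(0)=-1$.

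At $\gamma=0$ the system is $n'=q(0,h)/9$, $h'=(x-3n)/3$. Thus $h'(0)=0$ and
\[
h''=-V'(h),\qquad V(h)=-\frac h3+\frac19\int_0^hq(0,z)\,dz .
\]
The function $q(0,h)=2\int\varphi(h-\xi^2/2)\,d\xi$ is nondecreasing and tends to infinity with $h$. So $V$ is convex, strictly decreasing for $h\le0$, and tends to $+\infty$ in both directions. Hence $h$ oscillates periodically between $-1$ and a positive maximum. Let $X$ be its least period. Then $h(X)=-1$ and $h'(X)=0$, so $n(X)=X/3$.

For small $\gamma$, the solution of \eqref{ode} exists on $[0,X]$ and depends smoothly on $\gamma$. There is $x_0>0$, independent of $\gamma$, such that $h<0$ on $[0,x_0]\cup[X-x_0,X]$, while $h>0$ somewhere between. Define $F_\gamma$ by the first formula in \eqref{ansatz} for $0\le x\le X$, and by zero elsewhere. It is smooth. Extend $m$ by the constants $1$ on the left and $M_\gamma=1+\gamma n(X)$ on the right, and put $\psi=-\int_r^\infty A\,dr'/r'$. By \eqref{logU} and \eqref{ode}, $\gamma^2h+\log U$ is constant on $[0,X]$. So $F_\gamma$ is a function of $U\cosh\zeta$ there, and we have a static solution. Since $3M_\gamma=3+\gamma X+O(\gamma^2)$, the support lies in $3<r<3M_\gamma$.

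On $[0,X]$, $(D-\frac13)/\gamma$ is a smooth function of $(\gamma,x)$. Thus $\xi=(\log D-\log w)/2\gamma$ is a smooth function of $\gamma$, $x$ and $(w-\frac13)/\gamma$. Therefore
\[
F_\gamma(r,w)=\frac1\gamma\,G_\gamma\Big(\frac{r-3}{\gamma},\frac{w-1/3}{\gamma}\Big),
\]
where the $G_\gamma$ are supported in a fixed compact set and converge in $C^\infty$ to some $G_0\ne0$. This gives (i), and (ii) follows by scaling. In the same way, $m_r$ and $\psi_r$ are functions of $(r-3)/\gamma$ that are bounded in $C_c^\infty$. Their $L^1$ norms are $O(\gamma)$ and their $W^{\sigma,p}$ norms are $O(\gamma^{1/p-\sigma})$ for $\sigma\ge0$. This gives (iii).
\end{proof}

\begin{remark}
At the maximum of $h$ the potential $U$ has a nondegenerate minimum. So the spacetimes of Theorem \ref{thm-existence} have a stable photon sphere, although their matter is arbitrarily light and satisfies the dominant energy condition.
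\end{remark}

\begin{proof}[Proof of Corollary \ref{cor-mass}]
The ratio $M_\gamma/M$ takes every value in some interval $(1,\lambda_0)$, which by scaling does not depend on $M$. Write $M_+/M=\lambda^j$ with $\lambda$ in this interval and $j$ an integer. For $0\le i<j$, place in $3\lambda^iM<r<3\lambda^{i+1}M$ the shell that raises the mass from $\lambda^iM$ to $\lambda^{i+1}M$. The outer shells change $\psi$ on the inner ones only by an additive constant, which does not affect \eqref{ansatz}.
\end{proof}

\section{Reduction to small mass in $L^2$}

The following identities are proved in the Appendix:
\begin{gather}
A_v+\Big(\frac{e^\psi}{2}(DA-Q)\Big)_r=e^\psi\Big(\frac Qr-\frac{mA}{r^2}\Big),\label{idA}\\
(Q+DA)_v+\Big(\frac{e^\psi}{2}(D^2A-B)\Big)_r=0,\label{idS}\\
(e^\psi m)_r=\frac{e^\psi}{2}(A+Q),\label{idy}\\
\psi_v=-\frac{e^\psi}{2r}(DA-Q)-\frac\Gamma2,\qquad \Gamma(v,r)=\int_r^\infty e^\psi(3Q-A)\frac{dr'}{r'^2}.\label{idpsi}
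\end{gather}
We also show there that
\begin{equation}\label{basic}
\psi\le0,\qquad 0<e^\psi m\le M_+,\qquad \int_{2M}^\infty e^\psi(A+Q)\,dr\le2M_+,
\end{equation}
and that if $D(v_1,r)\le0$, then $D(v,r)\le0$ for all $v\ge v_1$. By a \emph{ray} we mean an outgoing radial light ray, that is, a solution of $\dot r=e^\psi D/2$.

\begin{lemma}\label{lem-horizon}
The radius $r_A(v)=\max\{r:D(v,r)\le0\}$ is nondecreasing and has a limit $2M_\infty\in[2M,2M_+]$. There is an outermost ray $r_H(v)$, $v\ge0$, that stays in $r\le2M_\infty$, and $r_A\le r_H$. In the region $r\ge r_H(v)$ we have $0\le D\le1$, and $m\le M_+$ is nondecreasing in $r$. The horizon mass $M_H(v)=m(v,r_H(v))$ satisfies
\begin{equation}\label{MH}
\dot M_H=\frac{e^\psi}{4}(B+DQ)\Big|_{r=r_H}\ge0,\qquad M_H\to M_\infty,\qquad r_H\to2M_\infty .
\end{equation}
The norm $\|F(v)\|_\ext$ is nonincreasing.
\end{lemma}

\begin{proof}
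The condition $D\le0$ persists at fixed $r$, so $r_A\ge2M$ is nondecreasing. For $r\ge r_A$ we have $m_r\ge0$, hence $r_A/2=m(v,r_A)\le M_+$.

Let $r_j$ be the ray through $(j,2M_\infty+1/j)$, followed backward in time. If $r_j(v_1)\le r_A(v_1)$ for some $v_1$, then $r_j$ could not later cross the line $r=r_A(v_1)$, on which $\dot r\le0$. This is a contradiction. So $r_j>r_A$, and $r_j$ is defined and increasing on $[0,j]$. A subsequence converges to a ray $r_H$ with $r_A\le r_H\le2M_\infty$. Any ray that stays in $r\le2M_\infty$ lies below each $r_j$, and hence below $r_H$.

The formula for $\dot M_H$ follows from \eqref{radial} and \eqref{mv}, and the limits follow from $r_A\le2M_H\le r_H$. On $r=r_H$ a photon has velocity $-e^\psi w/2<0$ relative to the ray. So photons can only leave the exterior region, which gives the last claim.
\end{proof}

Far from the hole, the gas disperses without any smallness assumption.

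\begin{lemma}\label{lem-far}
There is $M_*\in[M_\infty,M_+]$ such that, for every compact interval $J\subset(4M_*,\infty)$,
\[
\int_0^\infty\!\!\int_J(A+Q+B)\,dr\,dv<\infty,
\]
and $m\to M_*$, $\psi\to0$ uniformly on $J$ as $v\to\infty$.
\end{lemma}

\begin{proof}
Put $P=D^2A-2DQ+B=r^{-2}\int(D-w)^2w^{-2}F\,dw\ge0$. Where $D>0$, equations \eqref{radial} and \eqref{mv} give
\[
\Big(\frac{2m_r}{D}\Big)_v-\Big(\frac{2m_v}{D}\Big)_r=\frac{4m\,m_v}{r^2D^2}.
\]
Subtracting this from twice \eqref{idA}, we get
\[
\Big(A-\frac QD\Big)_v+\Big(\frac{e^\psi P}{2D}\Big)_r=e^\psi\Big(\frac{2(r-3m)Q}{r^2D}-\frac{mP}{r^2D^2}\Big).
\]
So for a Lipschitz weight $b(r)$ supported where $D>0$,
\begin{equation}\label{farM}
\frac d{dv}\int b\Big(A-\frac QD\Big)dr=\int e^\psi\Big[\Big(b'-\frac{2mb}{r^2D}\Big)\frac{P}{2D}+\frac{2b(r-3m)}{r^2D}Q\Big]dr .
\end{equation}

Take $b=(1-4M_1/r)_+$, first with $M_1=M_+$. For $r>4M_1$ we have $D\ge\frac12$, so $A\le4m_r$ and $Q\le2m_r$. Thus the integral on the left of \eqref{farM} is bounded, and $\psi\ge-4M_+/r$. Moreover $r-3m\ge r/4$ and $b'-2mb/(r^2D)\ge b'(1-b)>0$. Hence $P+Q$ is integrable over $(0,\infty)\times J$ for compact $J\subset(4M_+,\infty)$. So is $A+B$, because $D^2A+B=P+2DQ$.

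By \eqref{mv}, the average of $m$ over such an interval has an integrable time derivative, so it converges. By \eqref{radial}, the difference of two such averages is integrable in time, so all the limits equal one number $M_*$. As $m$ is monotone in $r$, it converges to $M_*$ locally uniformly on $(4M_+,\infty)$. Also $M_*\ge M_\infty$, since $m\ge M_H$.

If $M_*<M_+$, take any $M_1\in(M_*,M_+)$. For large $v$ we have $m\le M_1$ on $[r_H,6M_+]$, and so $D\ge\frac12$ for all $r\ge4M_1$. Repeat the argument with $b$ multiplied by a cut-off equal to $1$ for $r\le5M_+$ and to $0$ for $r\ge6M_+$. The new term in \eqref{farM} is integrable in time by the first step. This extends both conclusions to $(4M_1,\infty)$, and we let $M_1\downarrow M_*$.

Finally, for $r\in J$, large $v$ and any large $R$,
\[
|\psi(v,r)|\le\frac4r\big(m(v,R)-m(v,r)\big)+\frac{4M_+}{R}.
\]
So $\psi\to0$ uniformly on $J$.
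\end{proof}

The difference $M_*-M_\infty$ is the mass that neither falls in nor escapes. We now bound it by the $L^2$ norm.

\begin{proposition}\label{prop-mass}
If $\|F(v_0)\|_\ext\le\varepsilon M_\infty^2$ for some $v_0$ and some $\varepsilon>0$, then
\[
M_*^2-M_\infty^2\le C\varepsilon M_*^2 .
\]
\end{proposition}

\begin{proof}
Fix $v_1\ge v_0$ with $M_H(v_1)\ge M_\infty/2$. Let $0\le\chi(r)\le1$ be smooth, equal to $1$ for $r\le5M_*$ and to $0$ for $r\ge6M_*$. Write
\[
I[Z](v)=\int_{r_H}^\infty\chi\,e^\psi\,\frac m{r^2}\,Z\,dr .
\]
By \eqref{idA},
\[
\frac d{dv}\int_{r_H}^\infty\chi A\,dr=-\frac{e^\psi Q}{2}\Big|_{r_H}+\int\chi'\frac{e^\psi}{2}(DA-Q)\,dr+\int_{r_H}^\infty\chi e^\psi\frac Qr\,dr-I[A].
\]
The term with $\chi'$ is integrable in time by Lemma \ref{lem-far}. Since $A\ge0$, for all $T>v_1$,
\begin{equation}\label{av1}
\int_{v_1}^TI[A]\,dv\le C_F+\int_{v_1}^T\!\!\int_{r_H}^\infty\chi e^\psi\frac Qr\,dr\,dv .
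\end{equation}
By \eqref{mv},
\[
\frac d{dv}\int_{r_H}^\infty\chi\frac{m^2}{r^2}\,dr=\frac12I[B-D^2A]-\frac{M_H^2}{r_H^2}\,\dot r_H .
\]
The integral on the left is bounded, $\dot r_H$ is integrable, and $D^2\le1$. Thus
\begin{equation}\label{av2}
\int_{v_1}^TI[B]\,dv\le C_F+\int_{v_1}^TI[A]\,dv .
\end{equation}
Now split the integral defining $Q$ at $w=2r/m$. The part with $w\ge2r/m$ is at most $mB/2r$. Call the other part $Q^\flat$. Since $m\ge M_H$ and $r_H\ge2M_H$, the Cauchy--Schwarz inequality gives
\[
\int_{r_H}^\infty\frac{Q^\flat}{r}\,dr\le\|F\|_\ext\Big(\int_{2M_H}^\infty\int_0^{2r/M_H}r^{-5}w^{-1/2}\,dw\,dr\Big)^{1/2}\le\frac{C\|F\|_\ext}{M_H^2}\le C\varepsilon .
\]
So the last term in \eqref{av1} is at most $\frac12\int_{v_1}^TI[B]\,dv+C\varepsilon T$. Together with \eqref{av2} and $Q\le(A+B)/2$, this yields
\[
\int_{v_1}^TI[A+Q]\,dv\le C_F+C\varepsilon T .
\]
Hence $I[A+Q](v_j)\le C\varepsilon$ along some sequence $v_j\to\infty$.

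Let $y=e^\psi m$. By \eqref{idy}, $(y^2)_r=ye^\psi(A+Q)\le me^\psi(A+Q)$. Also $y\le M_\infty$ at $r=r_H$. Therefore
\[
y(v_j,5M_*)^2\le M_\infty^2+25M_*^2\,I[A+Q](v_j).
\]
The left side tends to $M_*^2$ by Lemma \ref{lem-far}.
\end{proof}

\section{Nonlinear damping in $L^2$}

In this section we assume \eqref{small} with $\varepsilon_0$ small, and we rescale so that $M_\infty=1$. By Proposition \ref{prop-mass}, $M_*\le1+C\varepsilon_0$. So for all large $v$,
\begin{equation}\label{late}
0.99\le M_H\le m(v,7)\le1.01,\qquad e^{\psi(v,6)}\ge\tfrac12,\qquad \mu(v):=m(v,6)-M_H\le C\varepsilon_0 .
\end{equation}
We consider only such $v$. Put
\[
a=r-3M_H,\qquad D_H=1-\frac{2M_H}{r},\qquad \rho^2=a^2+\big(w-\tfrac13\big)^2 .
\]
Thus $\rho$ is the distance in phase space to the current photon sphere. On $r_H\le r\le6$ define
\[
d\sigma=e^\psi r^{-2}w^{-2}F\,dr\,dw,\qquad K=\int\rho^2\,d\sigma,\qquad N=\int(1+w)\,d\sigma .
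\]
By \eqref{idy},
\begin{equation}\label{N}
N=\int_{r_H}^6e^\psi(A+Q)\,dr=2e^{\psi(v,6)}m(v,6)-2e^{\psi(v,r_H)}M_H .
\end{equation}
Since $\psi$ increases with $r$, this gives $\mu\le N\le3$. The next lemma says that the energy cannot concentrate at the photon sphere.

\begin{lemma}\label{lem-conc}
We have $\sigma\{\rho\le\ell\}\le C\varepsilon_0\ell$ for $0<\ell\le\frac1{10}$, and $N^3\le CK$.
\end{lemma}

\begin{proof}
On the disc $\{\rho\le\ell\}$ the measure $\sigma$ is at most $CF\,d\nu$, and the disc has $\nu$-measure at most $C\ell^2$. The first bound follows by Cauchy--Schwarz. Off the disc, $1+w\le C\rho^2/\ell^2$. So $N\le C\varepsilon_0\ell+CK/\ell^2$. Take $\ell=N/30$ and absorb the first term.
\end{proof}

Let $\theta(r)\ge0$ be smooth, equal to $1$ for $r\le2.1$ and to $0$ for $r\ge2.5$. For a small constant $\kappa>0$, we use the weights
\[
\alpha=-a,\qquad \beta=2aD_H-\kappa\theta .
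\]
Multiply \eqref{idS} by $\alpha$ and \eqref{idA} by $\beta$, and integrate by parts in $r$. The resulting bulk term is $\int\mathcal P\,d\sigma$, where
\[
\mathcal P=\frac{\alpha_r}{2}(D^2-w^2)+\frac{\beta_r}{2}(D-w)+\beta\Big(\frac wr-\frac m{r^2}\Big).
\]
With $\delta=D-D_H=-2(m-M_H)/r$, this equals
\begin{equation}\label{P}
\mathcal P=\frac{(w-D_H)^2}{2}+\frac{2wa^2}{r^2}-\frac{\delta^2}{2}+\frac{a\delta}{r}+\kappa\Big[\theta\Big(\frac m{r^2}-\frac wr\Big)+\frac{\theta'}{2}(w-D)\Big].
\end{equation}

\begin{lemma}\label{lem-positive}
For a suitable absolute $\kappa>0$, we have $\mathcal P\ge c\rho^2-C\mu^2$ for $r_H\le r\le6$ and $w>0$. Consequently $\int\mathcal P\,d\sigma\ge cK$.
\end{lemma}

\begin{proof}
Let $\mathcal P_1$ be the sum of the first two terms of \eqref{P}. Let $\mathcal P_2$ be the bracket, with $m,D$ replaced by $M_H,D_H$. We claim that $\mathcal P_1+\kappa\mathcal P_2\ge c\rho^2$.

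Suppose $r\ge2.5$. Then $\mathcal P_2=0$ and $D_H\ge\frac15$. If $w\le\frac1{10}$, then $\mathcal P_1\ge\frac1{200}$ and $\rho$ is bounded. If $w\ge\frac1{10}$, then $\mathcal P_1$ controls $a^2$ and $(w-D_H)^2$. It therefore controls $\rho^2$, because $D_H-\frac13=2a/3r$.

Suppose $r\le2.5$, so that $|a|\ge0.4$. On the set $\{r\le2.1,\ w\le\frac1{10}\}$ we have $\mathcal P_2\ge\frac16$. Off this set, $\mathcal P_1\ge c(1+w^2)$ and $|\mathcal P_2|\le C(1+w)$. For small $\kappa$ we get $\mathcal P_1+\kappa\mathcal P_2\ge c(1+w^2)$ in both cases, and the claim follows.

Since $\rho\ge0.4$ where $\theta\neq0$, the difference $\mathcal P-\mathcal P_1-\kappa\mathcal P_2$ is bounded by $C(\delta^2+|\delta|\rho)$. As $|\delta|\le2\mu$, the pointwise inequality follows.

It implies that $\mathcal P\ge\frac c2\rho^2$ outside a disc $\{\rho\le C\mu\}$, whose radius is less than $\frac1{10}$ by \eqref{late}. By Lemma \ref{lem-conc} and $\mu\le N$,
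\[
\int\mathcal P\,d\sigma\ge\frac c2K-C\mu^2\sigma\{\rho\le C\mu\}\ge\frac c2K-C\varepsilon_0\mu^3\ge\Big(\frac c2-C\varepsilon_0\Big)K .
\]
This proves the last statement when $\varepsilon_0$ is small.
\end{proof}

\begin{proposition}\label{prop-convergence}
Under \eqref{small} we have $M_*=M_\infty$. As $v\to\infty$, $\sup_{r\ge r_H}|\psi|\to0$, and for every $R$,
\[
E_R(v)\to0,\qquad \sup_{r_H\le r\le R}|m-M_\infty|\to0 .
\]
\end{proposition}

\begin{proof}
Let $\chi$ be a cut-off equal to $1$ for $r\le6$ and to $0$ for $r\ge7$. Define
\[
W(v)=C_0-\int_{r_H}^\infty\chi\big[\alpha(Q+DA)+\beta A\big]\,dr .
\]
On $[r_H,2.1]$ we have $a<0\le D_H$, so $\beta\le-\kappa$. On $[2.1,7]$ we have $D\ge c$, so $A\le Cm_r$. Also $Q+DA=2m_r$. Thus, if $C_0$ is large,
\begin{equation}\label{W}
W\ge1+\kappa\int_{r_H}^7A\,dr .
\end{equation}
We differentiate $W$ using \eqref{idA} and \eqref{idS}. There are four contributions.

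(a) The bulk term over $[r_H,6]$ is $-\int\mathcal P\,d\sigma\le-cK$.

(b) The terms over $[6,7]$ are bounded by $h(v)=C\int_6^7(A+Q+B)\,dr$. This is integrable in time by Lemma \ref{lem-far}.

(c) By \eqref{MH}, the boundary term at $r=r_H$ is $2\alpha\dot M_H+\beta e^\psi Q/2$. It is at most $C\dot M_H$, because $\beta<0$ there.

(d) The time dependence of $\alpha$ and $\beta$ gives at most $C\dot M_H(1+\int_{r_H}^7A\,dr)$.

By \eqref{W} we conclude that
\[
\dot W\le-cK+C\dot M_HW+h .
\]
Both $\dot M_H$ and $h$ are integrable, so Gronwall's inequality shows that $W$ is bounded and $K$ is integrable. By Lemma \ref{lem-conc},
\begin{equation}\label{N3}
\int^\infty N^3\,dv<\infty .
\end{equation}
Since $\mu\le N$ and $\mu\to M_*-M_\infty$, we get $M_*=M_\infty$. The uniform convergence of $m$ follows from its monotonicity in $r$.

Let $\Psi(v)=-\psi(v,r_H)=\sup_{r\ge r_H}|\psi|$. By \eqref{N}, $N-2(1-e^{-\Psi})\to0$. By \eqref{idpsi} and \eqref{basic},
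\[
\dot\Psi=-\frac{e^\psi Q}{2r}+\frac\Gamma2\le C_F .
\]
If $\Psi(v_j)\ge2\tau>0$ along a sequence $v_j\to\infty$, then $\Psi\ge\tau$ on $[v_j-\tau/C_F,v_j]$. This contradicts \eqref{N3}. So $\Psi\to0$, and then $E_R\to0$ by \eqref{idy}.
\end{proof}

\section{Exponential decay}

We keep the normalization $M_\infty=1$, and constants may now depend on the solution. The variable $\omega=e^{2\psi}w$ is useful because, along a photon path (see the Appendix),
\begin{equation}\label{omega}
\dot r=\frac{e^\psi D-e^{-\psi}\omega}{2},\qquad \frac{\dot\omega}{\omega}=\frac{e^\psi}{r}\Big(\frac{4m}{r}-1-w\Big)-\Gamma .
\end{equation}
These equations involve only radial integrals of the matter. By a \emph{photon} we mean here a path in the support of $F$.

\begin{lemma}\label{lem-compact}
If $R$ is large enough, all photons in $r\ge R$ have $w<D$. There are then a time $v_1$ and a compact set $\mathcal C\subset(0,\infty)^2$ such that any photon lying in $r_H\le r\le R$ at a time $v\ge v_1$ satisfies $r_H\le r\le R$ and $(r,\omega)\in\mathcal C$ throughout $[v_1,v]$.
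\end{lemma}

\begin{proof}
For $r\ge R_1=100M_+$ we have $e^\psi\ge0.96$ and $-\Gamma\le2M_+/r^2$. So $\dot\omega/\omega\le-1/2r$, while $\dot r\le\frac12$. Hence $r\omega$ does not increase while $r\ge R_1$. A photon that enters this region from inside has $\omega\le w\le D\le1$, and the initial support is compact. So $\omega\le C/r$ for all photons in $r\ge R_1$, which proves the first claim.

It follows that a photon in $r_H\le r\le R$ was in that region at all earlier times. By Proposition \ref{prop-convergence} and \eqref{basic}, we can choose $v_1$ so that $|m-1|$, $|\psi|$ and $|\Gamma|$ are at most $10^{-4}$ in that region for $v\ge v_1$. Then $\dot\omega<0$ for large $\omega$, which gives an upper bound. Suppose $\omega\le\frac1{20}$. By \eqref{omega}, $\dot\omega>0$ if $r\le3.5$, and $\dot r\ge\frac17$ if $r\ge3.5$. So during any time interval on which $\omega\le\frac1{20}$, $\log\omega$ can decrease only for a total time $7R$, and at a bounded rate. Since the support at time $v_1$ is compact, this gives a lower bound.
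\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-damping}]
The convergence of $\psi$ is part of Proposition \ref{prop-convergence}. A ray outside $r_H$ eventually exceeds $r=2$. It cannot remain bounded, since its speed would then have a positive limit. So $r_H$ is the event horizon.

It suffices to prove \eqref{decay} for $R$ as in Lemma \ref{lem-compact}. At $r=R$ we have $B\le D^2A$, so $m(v,R)$ decreases to $1$. Hence $M_H\le1\le m(v,R)$, and $|m-1|\le E_R/2$ on $[r_H,R]$. It remains to estimate
\[
\eta(v)=\sup_{v'\ge v}E_R(v'),
\]
which tends to zero.

Let $\bar\psi(v)$ be the average of $\psi$ over $[R-1,R]$, and put $\tilde\omega=e^{-2\bar\psi}\omega$. On $[r_H,R]$, both $\psi$ and $\Gamma$ differ from their averages over $[R-1,R]$ by $O(\eta)$. So by \eqref{idpsi} and \eqref{omega}, the photons of Lemma \ref{lem-compact} satisfy
\[
\frac d{dv}(r,\tilde\omega)=e^{\bar\psi}Y(r,\tilde\omega)+O(\eta),\qquad
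Y(r,w)=\Big(\frac{D_0-w}{2},\ \frac wr\Big(\frac4r-1-w\Big)\Big),
\]
where $D_0=1-2/r$. Here $Y$ is the Schwarzschild vector field, and $\bar\psi\to0$. The function
\[
G(r,w)=\frac{(r-3)(D_0-w)}{r\sqrt w}\qquad\text{satisfies}\qquad
YG=\frac1{r\sqrt w}\Big(\frac{(w-D_0)^2}{2}+\frac{2w(r-3)^2}{r^2}\Big).
\]
Let $\rho$ now denote the distance to $(3,\frac13)$. On compact subsets of $(0,\infty)^2$ we have $YG\ge c\rho^2$, $|G|\le C\rho^2$ and $|\nabla G|\le C\rho$.

Fix a large $v$, a photon in $r_H\le r\le R$ at time $v$, and put $\eta_1=\eta(v/2)$. On $[v/2,v]$, $G=G(r,\tilde\omega)$ is bounded and
\begin{equation}\label{lyap}
\dot G\ge c\rho^2-C\eta_1^2\ge c'|G|-C\eta_1^2 .
\end{equation}
Integrate $\dot G\ge c'G-C\eta_1^2$ up to time $v$, and $\dot G\ge-c'G-C\eta_1^2$ from time $v/2$. This gives
\[
|G|\le C\tau^2\quad\text{on }[\tfrac58v,\tfrac78v],\qquad \tau=\eta_1+e^{-c'v/16}.
\]
By \eqref{lyap}, the integral of $\rho^2$ over $[\frac34v,\frac34v+1]$ is at most $C\tau^2$. Since $|\dot\rho|\le C(\rho+\eta_1)$, we get $\rho\le C\tau$ at time $\frac34v$.

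So all the photons that contribute to $E_R(v)$ come from a set of $\nu$-measure at most $C\tau^2$. The flow preserves $\nu$ and $F$, and the weights in $E_R$ are bounded on $\mathcal C$. Hence $E_R(v)\le C\tau^2$. The nonincreasing function $z(v)=\max\{\eta(v),e^{-c'v/8}\}$ therefore satisfies $z(2v)\le C_1z(v)^2$ for large $v$. Choose $v_2$ large with $C_1z(v_2)\le\frac12$. Then $C_1z(2^jv_2)\le2^{-2^j}$ for all $j$, and $z$ decays exponentially.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor-threshold} and \ref{cor-invariant}]
If $s\ge\frac2p-1$, then functions in $W^{s,p}(\mathbb R^2)$ supported in $\mathcal C$ embed continuously in $L^2$, and Theorem \ref{thm-damping} applies. If $s<\frac2p-1$, Theorem \ref{thm-existence} gives arbitrarily small data with constant nonzero local energy. For a time-periodic solution, $r_A$ is constant, so $r_H=r_A$ and $E_R$ is periodic. By \eqref{decay}, condition \eqref{small} would force $F=0$ outside the horizon.
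\end{proof}

\begin{remark}
We have not determined the best constant $\varepsilon_0$, nor the long time behavior of solutions with large $L^2$ norm. Spherical symmetry is used throughout, and we make no claim about rotating black holes.
\end{remark}

\section{Appendix}

Here we derive the equations and identities used above and solve the Cauchy problem. Global results of this kind are usually obtained from extension principles such as \cite{dafermos-rendall}. In the present coordinates a direct argument is short.

With $v$ as time, a null geodesic obeys Hamilton's equations in $(r,P_r)$ with
\begin{equation}\label{ham}
H=-P_v=\frac{e^\psi}{2}\Big(DP_r+\frac{L}{r^2P_r}\Big)=\frac{e^\psi}{2}P_r(D+w).
\end{equation}
We have $P^v=e^{-\psi}P_r$ and $P^r=P_r(D-w)/2$, and the invariant volume on the null cone is $\pi r^{-2}\,dL\,dP_r/P_r$. The Einstein equations are
\[
\psi_r=4\pi rT_{rr},\qquad m_r=-4\pi r^2T^v{}_v,\qquad m_v=4\pi r^2T^r{}_v .
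\]
The angular equation follows from these by the Bianchi identity. Since
\[
(A,Q,B)=4\pi^2\iint(1,w,w^2)\,P_rf\,dP_r\,dL,
\]
they are \eqref{radial} and \eqref{mv}. From \eqref{radial} we get \eqref{idy} and $(e^\psi D)_r=e^\psi(2m/r^2-Q/r)$. So Hamilton's equations are
\[
\dot r=\frac{e^\psi}{2}(D-w),\qquad \frac{\dot P_r}{P_r}=e^\psi\Big(\frac wr-\frac m{r^2}+\frac{Q-wA}{2r}\Big),
\]
which gives \eqref{vlasov}. At fixed $L$, the invariant area $dr\,dP_r$ is a constant multiple of $d\nu$. Conversely, a solution of \eqref{ev} gives an Einstein--Vlasov solution $f=F\varrho(L)$ for any $0\le\varrho\in C_c^\infty(0,\infty)$ with $2\pi^2\int L\varrho\,dL=1$.

Now assume only \eqref{vlasov} and \eqref{radial}. Taking the moment of the Vlasov equation against $P_r$ gives \eqref{idA}. The moment against $wP_r$ gives
\[
Q_v+\Big(\frac{e^\psi}{2}(DQ-B)\Big)_r=e^\psi\Big[\Big(\frac m{r^2}-\frac Dr\Big)Q+\frac{AB-Q^2}{2r}\Big].
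\]
With $\Phi=e^\psi(B-D^2A)/4$, the two identities combine into $Q_v+DA_v=2\Phi_r+2A\Phi/r$. Differentiating the equation for $m_r$ in $v$, we find
\[
(m_v-\Phi)_r=-\frac Ar(m_v-\Phi).
\]
Since $m_v-\Phi=0$ for large $r$, \eqref{mv} holds everywhere, and \eqref{idS} follows. Identity \eqref{idpsi} is obtained by inserting \eqref{idA} in $\psi=-\int_r^\infty A\,dr'/r'$ and integrating by parts. Along a photon path it gives $\dot\psi=e^\psi(Q-wA)/2r-\Gamma/2$, and \eqref{omega} follows.

\begin{proposition}
Data satisfying 1)--3) give a unique smooth solution of \eqref{ev} on $\{v\ge0,\ r\ge2M\}$, with $F\ge0$ compactly supported on bounded time intervals. It satisfies \eqref{basic}, and $D\le0$ persists at each fixed $r$.
\end{proposition}

\begin{proof}
Given $F$, equations \eqref{radial} are linear ODEs for $\psi$ and $m$, which we solve inward from the values $0$ and $M_+$. Suppose $F$ is supported in a fixed compact subset of $(0,\infty)^2$. Then the vector field in \eqref{vlasov} is locally bounded in $C^1$ in terms of $\|F\|_{C^1}$, and on bounded sets it is a Lipschitz function of $F$ in $C^0$. So the usual iteration is bounded in $C^1$ and contracts in $C^0$, for a time depending only on the support and the $C^1$ norm. Higher derivatives obey linear estimates. This gives a unique smooth local solution.

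To restart from a cone on which $F$ does not vanish at $r=2M$, extend $F$ smoothly to $r>M$. If $D\le0$ at $r=2M$ on that cone, then for a short time no photon enters $r\ge2M$. So the solution in $r\ge2M$ is nonnegative and independent of the extension. By \eqref{mv}, $D_v\le e^\psi AD^2/2r$. Hence $D\le0$ persists at fixed $r$, and in particular at $r=2M$. So $m(v,2M)\ge M$, and \eqref{basic} follows from \eqref{idy}.

It remains to bound the support and the $C^1$ norm on a finite interval $[0,T)$. By \eqref{basic}, $\Gamma$ is bounded. At $r=2M$ we have $DA-Q\le0$, so \eqref{idpsi} gives $\psi_v\ge-C$. Thus $\psi$ is bounded, and then so is $m$. In \eqref{omega} we have $\dot r\le\frac12$ and $\dot\omega/\omega\le C$, so $r$ and $\omega$ are bounded above on the support. Then $\dot\omega/\omega$ is bounded below as well, and the support stays in a compact set. Since $F$ is bounded, so are $A$, $Q$, $m_r$, $\psi_r$ and $\Gamma_r$. Therefore the vector field \eqref{omega} is bounded in $C^1$ as a function of $(r,\omega)$. This bounds the first derivatives of $F$ in $(r,\omega)$, and hence in $(r,w)$. The solution extends beyond $T$.
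\end{proof}

\end{document}
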